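\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fh}{\widehat{\mathcal F}}
\newcommand{\Bh}{\widehat{\mathcal B}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Lagrangian controllability by a rigid ball]{Lagrangian controllability of a compressible viscous fluid stirred by a rigid ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

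\begin{abstract}
A rigid ball moves in a container filled with a viscous compressible fluid, which adheres to the wall and to the ball. The only controls are a force and a torque applied to the ball. We prove that these six inputs control the position of the whole fluid, provided the radius of the ball is below a threshold depending only on the container. Starting at rest or close to rest, every volume-preserving rearrangement of the fluid particles can be achieved with arbitrary accuracy in mean square. At the same time the ball is brought arbitrarily close to any prescribed position, without collision. The result holds in every smooth bounded domain of $\R^3$, for all adiabatic exponents $\gamma>3/2$ and for all finite-energy weak solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Throughout the paper, $\Omega\subset\R^3$ is a bounded domain with $C^\infty$ boundary. It contains a rigid ball $\mc B(t)$ of radius $r$, center $h(t)$ and constant density $\rho_{\mc B}>0$. A viscous gas fills the remaining part $\mc F(t)=\Omega\setminus\overline{\mc B(t)}$. The density $\rho$ and velocity $u$ of the gas, and the linear and angular velocities $\ell=h'$ and $\omega$ of the ball, satisfy
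\begin{gather}
\partial_t\rho+\div(\rho u)=0,\qquad \partial_t(\rho u)+\div(\rho u\otimes u)=\div\sigma(u,p)\qquad\text{in }\mc F(t),\label{fluid}\\
m\ell'=-\int_{\partial\mc B(t)}\sigma(u,p)N\,d\Gamma+w,\qquad
J\omega'=-\int_{\partial\mc B(t)}(x-h)\times\sigma(u,p)N\,d\Gamma+\tau,\label{body}\\
u=0\quad\text{on }\partial\Omega,\qquad u=\ell+\omega\times(x-h)\quad\text{on }\partial\mc B(t).\label{bc}
\end{gather}
Here $m$ and $J$ are the mass and the moment of inertia of the ball, and $N$ is the unit normal pointing into it. With $\mathbb D(u)$ the symmetric gradient, the stress and the pressure are
\[
\sigma(u,p)=2\mu\mathbb D(u)+(\lambda\div u-p)\mathbb I_3,\qquad p=a\rho^\gamma,\qquad a>0,\quad\gamma>\tfrac32,\quad\mu>0,\quad\lambda+\mu\geq0 .
\]
The force $w(t)\in\R^3$ and the torque $\tau(t)\in\R^3$ are the controls.

Roy and Takahashi \cite{RT} showed that, for small data, a spring and a damper attached to the ball bring the system to rest with the ball at a given point. This prescribes the final position of the ball. A state of rest, however, also includes the position of every fluid particle, and these positions form an infinite-dimensional set. We ask which of them can be reached by acting on the ball alone. We shall prove that, approximately, all of them can.

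Let $\Omega^r=\{x\in\Omega:\dist(x,\partial\Omega)>r\}$. For $h\in\Omega^r$, let $\Bh(h)$ be the open ball of center $h$ and radius $r$, and let $\Fh(h)=\Omega\setminus\overline{\Bh(h)}$. A \emph{rearrangement} is a Borel map $\Phi:\Fh(h_0)\to\Fh(h_1)$ such that $|\Phi^{-1}(S)|=|S|$ for all Borel sets $S\subset\Fh(h_1)$. It need not be continuous or one-to-one.

We use the weak solutions of Feireisl \cite{Fe}. The functions $\rho$ and $u$ are extended by $\rho_{\mc B}$ and $\ell+\omega\times(x-h)$ in $\mc B(t)$, and by $0$ outside $\Omega$. The control is written as a force $f(t,x)$ per unit mass. When $\supp f(t,\cdot)\subset\mc B(t)$, this is exactly \eqref{fluid}--\eqref{bc} with
\begin{equation}\label{wtau}
w=\rho_{\mc B}\int f\,dx,\qquad \tau=\rho_{\mc B}\int(x-h)\times f\,dx .
\end{equation}
We fix a reference density $\overline\rho>0$ and define the energy relative to rest by
\[
E(t)=\int_\Omega\frac{\rho|u|^2}2\,dx+\frac a{\gamma-1}\int_{\mc F(t)}\Big(\rho^\gamma-\overline\rho^{\,\gamma}-\gamma\overline\rho^{\,\gamma-1}(\rho-\overline\rho)\Big)dx .
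\]
We write $E_0$ for the energy of the initial data.

\begin{defin}\label{def}
Let $f\in L^\infty((0,T)\times\Omega)$. A weak solution on $(0,T)$ consists of $h\in H^1(0,T)$ with $\mc B(t)\subset\Omega$, of $\omega\in L^2(0,T)$, and of
\[
0\leq\rho\in L^\infty(0,T;L^\gamma(\Omega))\cap C([0,T];L^1(\Omega)),\qquad u\in L^2(0,T;H^1_0(\Omega)),
\]
given in $\mc B(t)$ as above, with the following properties. The equation $\partial_t\rho+\div(\rho u)=0$ holds in $\mc D'((0,T)\times\R^3)$, and $\rho(0)$ is the initial density. Moreover
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Omega\Big(\rho u\cdot\partial_t\varphi+\rho u\otimes u:\nabla\varphi-\sigma(u,p):\nabla\varphi+\rho f\cdot\varphi\Big)dx\,dt=0
\end{equation}
for all $\varphi\in C_c^\infty((0,T)\times\Omega)$ with $\mathbb D(\varphi)=0$ near the closure of $\{(t,x):x\in\mc B(t)\}$. Finally, for almost every $t$,
\begin{equation}\label{energy}
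E(t)+\int_0^t\!\!\int_\Omega\Big(\mu|\nabla u|^2+(\lambda+\mu)(\div u)^2\Big)dx\,ds\leq E_0+\int_0^t\!\!\int_\Omega\rho f\cdot u\,dx\,ds .
\end{equation}
\end{defin}

We have listed only the properties that are used below. Such solutions exist for all data of finite energy, all bounded $f$ and all $T>0$ by \cite[Theorem 4.1]{Fe}. Strong solutions are a particular case.

A weak solution need not have a flow map, so we describe the particles by a measure on paths. A \emph{Lagrangian measure} of the solution is a finite Borel measure $\Pi$ on $C([0,T];\R^3)$ with two properties. It is concentrated on absolutely continuous solutions of $\xi'=u(t,\xi)$, and its image under $\xi\mapsto\xi(t)$ is $\rho(t)\mathbf 1_{\mc F(t)}dx$ for every $t$. The function $\mathbf 1_{\mc B(t)}$, and hence $\rho\mathbf 1_{\mc F(t)}$, solves the continuity equation with velocity $u$. A Lagrangian measure therefore exists by the superposition principle \cite[Theorem 8.2.1]{AGS}. If $u$ is Lipschitz in space, it is unique and is given by the flow of $u$.

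Our main result is the following.

\begin{thm}\label{main}
There exists $r_0>0$, depending only on $\Omega$, such that the following holds for $0<r<r_0$. Let $h_0,h_1\in\Omega^r$, let $\Phi:\Fh(h_0)\to\Fh(h_1)$ be a rearrangement, and let $\eps>0$. Then there exist $\widehat f\in C_c^\infty((0,1)\times\Omega;\R^3)$ and $T_0,\delta>0$ such that, for $T\geq T_0$, every weak solution on $(0,T)$ with
\begin{equation}\label{data}
f(t,x)=\frac1T\,\widehat f\Big(\frac tT,x\Big),\qquad h(0)=h_0,\qquad E_0\leq\frac1T
\end{equation}
has the following properties.
\begin{enumerate}
\item[(i)] For all $t\in[0,T]$, $\supp f(t,\cdot)\subset\mc B(t)$ and $\dist(\mc B(t),\partial\Omega)\geq\delta$. Thus there is no collision, and the control reduces to the force and torque \eqref{wtau} on the ball.
\item[(ii)] $|h(T)-h_1|\leq\eps$, and $E(t)\leq\eps$ for almost every $t$.
\item[(iii)] Every Lagrangian measure $\Pi$ of the solution satisfies
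\[
\int\big|\xi(T)-\Phi(\xi(0))\big|^2\,d\Pi(\xi)\leq\eps .
\]
\end{enumerate}
\end{thm}

For a solution with flow $X_u$ and initial density $\rho_0$, statement (iii) reads $\int_{\mc F(0)}|X_u(T,y)-\Phi(y)|^2\rho_0(y)\,dy\leq\eps$. For instance, a dye occupying any measurable set can be moved to any other set of the same volume, up to an arbitrarily small error. In particular it can be mixed as finely as one wishes, and a finely mixed dye can be collected again. Particles on $\partial\Omega$ never move, so the mean square cannot be replaced by the uniform norm.

The radius is fixed before $\Phi$ and $\eps$ are chosen, and the same ball serves for all targets and all accuracies. On the other hand, we obtain no bound on $T_0$, and the admissible initial energy depends on $\Phi$ and $\eps$. We do not know whether the theorem holds for every ball that fits in $\Omega$, or with $\tau=0$.

Theorem \ref{main} rests on its analogue for infinitely slow motions. For $h\in\Omega^r$ and $\ell,\omega\in\R^3$, let $V=V[h;\ell,\omega]$ solve
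\begin{equation}\label{stokes}
-\Delta V+\nabla\pi=0,\quad\div V=0\ \text{ in }\Fh(h),\qquad V=0\ \text{ on }\partial\Omega,\qquad V=\ell+\omega\times(x-h)\ \text{ on }\partial\Bh(h).
\end{equation}
A \emph{stroke} is a smooth map $(h,\omega):[0,1]\to\Omega^r\times\R^3$. Its \emph{end map} is the flow at time $1$ of $V[h(s);h'(s),\omega(s)]$. It is a volume-preserving diffeomorphism from the closure of $\Fh(h(0))$ onto the closure of $\Fh(h(1))$.

\begin{thm}\label{quasi}
There exists $r_0>0$, depending only on $\Omega$, such that for $0<r<r_0$ and $h_0,h_1\in\Omega^r$, every rearrangement $\Phi:\Fh(h_0)\to\Fh(h_1)$ is a limit in $L^2(\Fh(h_0))$ of end maps of strokes from $h_0$ to $h_1$.
\end{thm}

Let us place these results among earlier works. Weak solutions of the compressible fluid--rigid body system were constructed in \cite{DE,Fe} and strong solutions in \cite{BG}; see \cite{KNP} for weak--strong uniqueness and \cite{JNOR} for collisions. Controls acting on the body were used by Takahashi, Tucsnak and Weiss \cite{TTW} in an incompressible fluid and by Roy and Takahashi \cite{RT} in a compressible one. In these two papers, the only position that is prescribed is that of the body.

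Glass and Horsin proved that a patch of fluid can be steered by a boundary control, for the Euler equations \cite{GH1,GH2} and for the quasi-static Stokes system \cite{GH3}. For the incompressible Navier--Stokes equations, Liao, Sueur and Zhang \cite{LSZ} treated Navier slip conditions. Higaki, Liao and Sueur \cite{HLS} treated no-slip conditions in perforated domains. In all these works the control is an arbitrary function on an open set or on a part of the boundary. Nersesyan \cite{Ne} controlled the Lagrangian flow on the torus by finitely many Fourier modes, which act on the whole fluid. Agrachev and Kazandjian \cite{AK} studied a kinematic system on the torus controlled by translations.

Stirring by a moving agitator has been studied since Aref's work \cite{Ar}. The results closest to Theorem \ref{quasi} are those of Walker, Ishimoto, Gaffney and Moreau \cite{WIGM} and of Shum, Zoppello, Astwood and Morandotti \cite{SZAM,ZSM}. There, one actuated sphere in an unbounded Stokes flow controls a small number of passive particles. We know of no earlier result in which a single rigid body controls the position of all the particles of a viscous fluid.

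Our proof uses several known ideas. The description of slow strokes by a connection and its holonomy is due to Shapere and Wilczek \cite{SW}. Density of a Lie algebra as a route to controllability on groups of diffeomorphisms appears in \cite{AC,AS2,AK}. Runge approximation is the main tool of \cite{GH1,GH2,GH3}. The difficulty here is that the ball generates only finitely many vector fields at each position, and they are not explicit. An expansion in $r$ cannot give density directly, because its error is fixed once $r$ is. We therefore reduce density to conditions on finite jets, which do survive a perturbation. The reduction combines a blow-up argument in the style of \cite{Si}, an inequality of Lasota--Yorke type \cite{LY}, and the production of low frequencies from two high ones, as in \cite{AS1}.

This reduction is carried out in Section \ref{sec:density}. In Section \ref{sec:stokes} we verify its hypotheses for the flows \eqref{stokes} and prove Theorem \ref{quasi}. Section \ref{sec:limit} returns to the compressible system and proves Theorem \ref{main}.

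\subsection*{Notation}
We write $e^{A}$ for the flow at time $1$ of a vector field $A$, and
\[
\phi^*Y=(\nabla\phi)^{-1}\,Y\circ\phi,\qquad [A,Y]=(A\cdot\nabla)Y-(Y\cdot\nabla)A=\frac d{dt}\Big|_{t=0}(e^{tA})^*Y .
\]
The space of real trace-free $3\times3$ matrices is $\mathfrak{sl}_3$. The space of divergence-free polynomial fields of degree at most $2$ is $\mc P$, and $j_xY\in\mc P$ is the Taylor polynomial of order $2$ at $x$ of a divergence-free field $Y$. For a bounded domain $M$ with smooth boundary, $\mathfrak X(M)$ is the space of divergence-free fields in $C^\infty(\overline M;\R^3)$ that are tangent to $\partial M$. A \emph{Stokes flow} is a solution of $-\Delta v+\nabla\pi=0$, $\div v=0$. We use the classical global and local $W^{k,q}$ estimates for the Stokes system, and the decay of exterior flows, from \cite[Chapters IV and V]{Ga}.

\section{A density criterion for divergence-free fields}\label{sec:density}

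Let $M\subset\R^3$ be a bounded domain with smooth boundary. We call $\g\subset\mathfrak X(M)$ \emph{stable} if it is a linear subspace, closed in $C^\infty(\overline M)$, and if $(e^A)^*Y\in\g$ for all $A,Y\in\g$. Such a space is closed under brackets. We denote by $G$ the group generated by the $e^A$, $A\in\g$, and we set $\g_x=\{Y\in\g:Y(x)=0\}$. The aim of this section is the following statement.

\begin{thm}\label{density}
Let $\g$ be stable and assume:
\begin{enumerate}
\item[(H1)] $\{Y(x):Y\in\g\}=\R^3$ for every $x\in M$;
\item[(H2)] $j_x\g=\mc P$ for some $x\in M$;
\item[(H3)] there are an open ball $D$ and a compact set $K$, with $D\subset K\subset M$ and $|M\setminus K|<|D|$, such that $\g_x\neq\g_{x'}$ whenever $x\in D$ and $x'\in K\setminus\{x\}$.
\end{enumerate}
Then for every $\psi\in C_c^\infty(M;\R^3)$, the field $\curl\psi$ is a locally uniform limit of a sequence in $\g$.
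\end{thm}

By (H1) the orbits of $G$ in $M$ are open, so $G$ acts transitively. Since $G$ preserves both $\g$ and the volume, (H2) holds at every point of $M$.

\subsection{Motion of pairs of points}

\begin{lem}\label{pairs}
If $x,x'\in M$ are distinct, then $\{Y(x'):Y\in\g_x\}=\R^3$.
\end{lem}

\begin{proof}
Let $k$ be the dimension of this space, and let $\mc O$ be the orbit of $(x,x')$ under the diagonal action of $G$. By the orbit theorem \cite{Su} and stability, $\mc O$ is an immersed submanifold of $M\times M$ whose tangent space at $(y,y')$ is $\{(Y(y),Y(y')):Y\in\g\}$. By (H1), its dimension is $3+k$ and both projections $\pi_1,\pi_2:\mc O\to M$ are submersions. The fiber of $\pi_1$ over $x$ gives a piece of submanifold $\Sigma\subset M$ of dimension $k$ through $x'$, to which all fields of $\g_x$ are tangent.

Suppose that $k\in\{1,2\}$. After a rigid motion and a shear, which preserve the volume, we have $x'=0$ and $\Sigma=\{y_i=0\text{ for }i>k\}$ locally. Send $Y\in\g$ to the Taylor polynomials of order $2$ at $0$ of the functions $Y_i|_\Sigma$, $i>k$. The target space has dimension $(3-k)\binom{k+2}2=6$. This map is onto by (H2), because the fields $q(y_1,\dots,y_k)e_i$ with $i>k$ are divergence-free. But it vanishes on $\g_x$, which has codimension $3$ in $\g$. This is a contradiction.

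Suppose that $k=0$. Then $\pi_1$ and $\pi_2$ are local diffeomorphisms, and $\g_y=\g_{y'}$ for all $(y,y')\in\mc O$. The two pull-backs of the volume to $\mc O$ are $G$-invariant, so $|\pi_2^*dy|=c\,|\pi_1^*dy|$ for a constant $c$. Exchanging $x$ and $x'$ if necessary, we may assume $c\geq1$.

The map $\pi_1$ is a covering. Indeed, given $y\in M$, take $A_1,A_2,A_3\in\g$ independent at $y$ and set $\phi_s=\exp(\sum s_iA_i)$. For $|s|$ small, $s\mapsto\phi_s(y)$ parametrizes a neighborhood of $y$. Its preimage is the disjoint union of the sheets $s\mapsto(\phi_s(y),\phi_s(y'))$, where $(y,y')\in\mc O$.

Hence $\pi_1$ has a smooth section $y\mapsto(y,\theta(y))$ over the ball $D$. It satisfies $\theta(y)\neq y$, $\g_{\theta(y)}=\g_y$ and $|\det\nabla\theta|=c$. By (H3), $\theta$ is one-to-one and takes its values in $M\setminus K$. This gives $|D|\leq|M\setminus K|$, a contradiction. Thus $k=3$.
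\end{proof}

\subsection{Estimate of an averaging operator}

Given $A_1,\dots,A_n\in\g$ and a nonnegative $\chi\in C_c^\infty(\R^n)$ of integral $1$, define
\begin{equation}\label{avg}
\mc MY=\int_{\R^n}\chi(s)\,\phi_s^*Y\,ds,\qquad\phi_s=\exp\Big(\sum_i s_iA_i\Big).
\end{equation}
By stability, $\mc M\g\subset\g$. Assume that the $A_i$ span $\R^3$ at each point of a compact set $L\subset M$, and that $\chi$ is supported close enough to $0$. Then $s\mapsto\phi_s(x)$ is a submersion on $\supp\chi$ for $x$ near $L$. Changing variables in three of the $s_i$, locally in $x$, we obtain
\begin{equation}\label{kernel}
\mc MY(x)=\int_M\mathsf k(x,y)Y(y)\,dy\qquad(x\text{ near }L),
\end{equation}
with a smooth kernel $\mathsf k$ that is compactly supported in $y$.

From now on we assume that Theorem \ref{density} fails for some $\psi$. By the Hahn--Banach theorem, there is a vector measure $\alpha$ with compact support in $M$ that annihilates $\g$ but not $\curl\psi$. Take fields $A_i$ that span $\R^3$ on $\supp\alpha$, and $\chi$ with small support. The functional $Y\mapsto\langle\alpha,\mc MY\rangle$ then has the same two properties. By \eqref{kernel}, we may therefore assume that $\alpha\in C_c^\infty(M;\R^3)$.

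The field $Z=\curl\alpha$ is not identically zero. Since $\curl(Y\times Y')=-[Y,Y']$ for divergence-free fields,
\begin{equation}\label{iso}
\int_M Z\cdot(Y\times Y')\,dx=0\qquad(Y,Y'\in\g).
\end{equation}
We place the origin at a point where $Z(0)\neq0$, and we fix a compact neighborhood $L\subset M$ of $\supp\alpha$.

We now make a new choice of the fields in \eqref{avg}. By (H2), we can take $A_i\in\g_0$ whose gradients at $0$ span $\mathfrak{sl}_3$. As $\mathfrak{sl}_3\,y=\R^3$ for $y\neq0$, these fields span $\R^3$ in a punctured neighborhood of $0$. By Lemma \ref{pairs} and compactness, we can add finitely many fields of $\g_0$ so that they span $\R^3$ on all of $L\setminus\{0\}$. For an integer $k\geq2$ and $\beta\in(k-1,k)$, put
\[
\g^k=\{Y\in\g:Y(x)=O(|x|^k)\},\qquad \mc N(Y)=\sup_{x\in M\setminus\{0\}}|x|^{-\beta}|Y(x)| .
\]
If $\supp\chi$ is small enough, independently of $k$ and $\beta$, then $\mc M\g^k\subset\g^k$ and
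\begin{equation}\label{conormal}
\|\mc MY\|_{\infty}\leq2\|Y\|_\infty,\qquad|\nabla^i\mc MY(x)|\leq C_i\,\mc N(Y)\,|x|^{\beta-i}\quad(x\in L\setminus\{0\},\ i\geq0).
\end{equation}
Away from $0$, the second bound follows from \eqref{kernel}. Near $0$, consider the rescaled fields $A_i(\varrho y)/\varrho$. They depend smoothly on $\varrho\in[0,\varrho_0]$ and span $\R^3$ for $\frac12\leq|y|\leq2$. So \eqref{kernel} holds in the variable $y$, with kernels that are bounded in $C^\infty$ uniformly in $\varrho$ and only involve points with $\frac14\leq|y|\leq4$. This proves \eqref{conormal}.

\begin{lem}\label{LY}
For every $\eta>0$ there is $C_\eta$ such that
\[
\mc N(\mc MY)\leq\eta\,\mc N(Y)+C_\eta\|Y\|_\infty\qquad(Y\in\g^k).
\]
\end{lem}

\begin{proof}
Otherwise there are $Y_n\in\g^k$ such that $\mc N(Y_n)\leq1/\eta$, $\|Y_n\|_\infty\to0$, and $W_n=\mc MY_n$ satisfies $\mc N(W_n)=1$.

\underline{Step 1: blow-up.} Choose $x_n\neq0$ with $|W_n(x_n)|\geq\frac12|x_n|^\beta$. Then $\eps_n=|x_n|\to0$. By \eqref{conormal} and the bound $|W_n(x)|\leq|x|^\beta$, a subsequence of $\eps_n^{-\beta}W_n(\eps_ny)$ converges locally uniformly in $\R^3$. Its limit $W$ is divergence-free, is nonzero, and satisfies $|W(y)|\leq|y|^\beta$. As $\beta$ is not an integer, $W$ is not a polynomial.

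\underline{Step 2: localization.} Fix an integer $q>\beta+3$ and write $\Delta_bW=W(\cdot+b)-W$. Since $W$ is not a polynomial, $U=\Delta_b^qW$ is nonzero for some $b\in\R^3$. Choose $A\in\g$ with $A(0)=b$ and set
\[
U_n=\eps_n^{-\beta}\big((e^{\eps_nA})^*-\mathrm{Id}\big)^qW_n\in\g .
\]
Then $U_n(\eps_ny)\to U(y)$ locally uniformly. Let $L'$ be a compact neighborhood of $\supp\alpha$ contained in the interior of $L$. We claim that
\begin{equation}\label{tail}
|U_n(x)|\leq C\big(1+|x|/\eps_n\big)^{\beta-q}\qquad(x\in L').
\end{equation}
For $|x|\leq C'\eps_n$, this follows from $\mc N(W_n)=1$. For $|x|\geq C'\eps_n$ with $C'$ large, it follows from \eqref{conormal} and the formula
\[
U_n=\eps_n^{-\beta}\int_{[0,\eps_n]^q}\big(e^{(t_1+\dots+t_q)A}\big)^*[A,[A,\dots[A,W_n]\dots]]\,dt ,
\]
in which there are $q$ brackets. In particular, $U\in L^1(\R^3)\cap L^\infty(\R^3)$.

\underline{Step 3: use of \eqref{iso}.} Let $c\in\R^3$ and $B\in\mathfrak{sl}_3$. Choose $A'\in\g$ with $A'(0)=c$, and $A''\in\g_0$ with $\nabla A''(0)=B$. We apply \eqref{iso} to $U_n$ and $(e^{\eps_nA'})^*(e^{tA''})^*U_n$, with $|t|$ so small that $e^{tA''}$ maps $\supp\alpha$ into the interior of $L'$. We set $x=\eps_ny$ and divide by $\eps_n^3$. By \eqref{tail} and dominated convergence,
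\[
\int_{\R^3}Z(0)\cdot\big(U(y)\times U_t(y+c)\big)\,dy=0,\qquad\text{where }U_t(y)=e^{-tB}U(e^{tB}y).
\]
This holds for all $c$. Taking the Fourier transform in $c$, we find
\begin{equation}\label{fourier}
Z(0)\cdot\Big(\overline{\widehat U(\xi)}\times e^{-tB}\widehat U\big(e^{-tB^\top}\xi\big)\Big)=0\qquad(\xi\in\R^3).
\end{equation}
As $\widehat U$ is continuous and nonzero, there is $\xi$ such that $v=\widehat U(\xi)\neq0$ and $Z(0)\cdot\xi\neq0$. Note that $\xi\cdot v=0$. Take $B$ with $B^\top\xi=0$ and differentiate \eqref{fourier} at $t=0$. This gives $Z(0)\cdot(\overline v\times Bv)=0$.

The restriction of such a $B$ to the plane $\xi^\perp$ is an arbitrary trace-free map of this plane. So the vectors $Bv$ span the complexification of $\xi^\perp$. For one of them, $\overline v\times Bv$ is a nonzero multiple of $\xi$. Hence $Z(0)\cdot\xi=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{density}}

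\begin{proof}
We show that Lemma \ref{LY} is incompatible with (H2). For $Y\in\g^k$, let $p(Y)$ be its Taylor term of degree $k$ at $0$, and let $\mc P^k=p(\g^k)$. We claim that $x_1^ke_2\in\mc P^k$ for all $k\geq2$. For $k=2$ this is (H2). The induction step follows from $[\g^2,\g^k]\subset\g^{k+1}$, from (H2), and from
\[
[\,x_1^2e_1-2x_1x_3e_3,\ x_1^ke_2\,]=k\,x_1^{k+1}e_2 .
\]

Choose $H\in\g_0$ with $\nabla H(0)=\operatorname{diag}(1,-1,0)$, and $\Lambda\geq1$ such that $\|(e^H)^*Y\|_\infty\leq\Lambda\|Y\|_\infty$ for all $Y$. We fix the parameters in the following order.

First, we take $k\geq2$ with $e^k>4\Lambda$. The operator $(e^H)^*$ acts on $\mc P^k$, and $x_1^ke_2$ is an eigenvector with eigenvalue $e^{k+1}$.

Second, we choose $\chi$. The action of $\mc M$ on $\mc P^k$ tends to the identity as $\supp\chi$ shrinks. So we can arrange that \eqref{conormal} holds and that $\mc T=\mc M\,(e^H)^*$ acts on $\mc P^k$ with spectral radius larger than $e^k$.

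Third, let $\Lambda_1>1$ bound the norm of $\mc T$ on $C^{k+1}(\overline M)$. We take $\beta\in(k-1,k)$ with $\Lambda_1^{k-\beta}\leq2$.

The operator $(e^H)^*$ is bounded for the norm $\mc N$. Lemma \ref{LY} with $\eta$ small therefore gives $\mc N(\mc TY)\leq\mc N(Y)+C\|Y\|_\infty$ on $\g^k$. We also have $\|\mc TY\|_\infty\leq2\Lambda\|Y\|_\infty$. For fixed $Y\in\g^k$, it follows that
\[
\mc N(\mc T^nY)\leq C(2\Lambda)^n,\qquad\|\mc T^nY\|_{C^{k+1}}\leq C\Lambda_1^n .
\]
Taylor's formula on the sphere of radius $\varrho\leq\varrho_0$ yields
\[
\sup_{|y|=1}|p(\mc T^nY)(y)|\leq C(2\Lambda)^n\varrho^{\beta-k}+C\Lambda_1^n\varrho .
\]
For $\varrho=\varrho_0\Lambda_1^{-n}$, the right-hand side is at most $C(4\Lambda)^n$. So the spectral radius of $\mc T$ on $\mc P^k$ is at most $4\Lambda<e^k$. This contradiction proves the theorem.
\end{proof}

\section{Controllability of the quasi-static system}\label{sec:stokes}

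We assume $r$ so small that $\Omega^r$ is nonempty and connected, and we set
\[
V_e(h,\cdot)=V[h;e,0],\qquad R_\omega(h,\cdot)=V[h;0,\omega]\qquad(e,\omega\in\R^3).
\]
These fields are smooth in $(h,x)$ up to the boundary. To see this, transport \eqref{stokes} to a fixed domain by volume-preserving diffeomorphisms that depend smoothly on $h$, and apply the implicit function theorem.

\subsection{The vector fields generated by strokes}

The end map of a stroke is unchanged by a reparametrization of time, with $\omega$ rescaled like $h'$. We may thus assume that $h'=\omega=0$ near $s=0$ and $s=1$. Strokes can then be concatenated and reversed, so the end maps of strokes from $h$ to $h$ form a group $G(h)$. We define
\[
\g(h)=\big\{Y\in\mathfrak X(\Fh(h)):\ e^{tY}\text{ is a uniform limit of elements of }G(h)\text{ for every }t\in\R\big\}.
\]

\begin{lem}\label{hol}
The space $\g(h)$ is stable and contains $R_\omega(h,\cdot)$. If $Y(h,x)$ is smooth and $Y(h,\cdot)\in\g(h)$ for all $h$, then the same is true of
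\[
\mc D_eY=(e\cdot\nabla_h)Y+[V_e,Y] .
\]
\end{lem}

\begin{proof}
The uniform closure of $G(h)$ is closed under composition. So $\g(h)$ is a linear space, by the formula $e^{t(A+Y)}=\lim(e^{tA/n}e^{tY/n})^n$. It is closed because a flow depends continuously on its field. It is stable because the flow of $(e^A)^*Y$ is $e^{-A}\circ e^{tY}\circ e^A$. Strokes with constant $h$ and $\omega$ show that $R_\omega\in\g(h)$.

If $X$ is the end map of a stroke from $h$ to $h'$, then $X^{-1}G(h')X=G(h)$, and hence $X^*\g(h')=\g(h)$. Let $X_t$ be the end map of the stroke $s\mapsto(h+ste,0)$. Then $X_t^*Y(h+te,\cdot)\in\g(h)$, and its derivative at $t=0$ is $\mc D_eY$.
\end{proof}

\subsection{Expansion for a small ball}

We fix a point $h_*\in\Omega$, and $\zeta_1>0$ such that $\dist(h_*,\partial\Omega)>2\zeta_1$. We write
\[
z=x-h,\qquad\zeta=|z|,\qquad\nu=z/\zeta .
\]
In the whole space, the analogues of $V_e$ and $R_\omega$ are
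\[
V_e^0(z)=\frac{3r}{4\zeta}\big(e+(e\cdot\nu)\nu\big)+\frac{r^3}{4\zeta^3}\big(e-3(e\cdot\nu)\nu\big),\qquad R^0_\omega(z)=r^3\,\frac{\omega\times z}{\zeta^3}.
\]
For a field $v$ with zero total flux through $\partial\Omega$, let $\mc Iv$ be the Stokes flow in $\Omega$ that has the same trace on $\partial\Omega$. We define
\[
\Gamma_\omega(h,\cdot)=(\mathrm{Id}-\mc I)\,\frac{\omega\times(\cdot-h)}{|\cdot-h|^3},
\]
which does not depend on $r$.

\begin{lem}\label{expansion}
Let $|e|,|\omega|\leq1$. For every multi-index $\kappa$ and every $i\geq0$, there is $C$ such that, for $r$ small, $|h-h_*|\leq\zeta_1$ and $r\leq\zeta\leq\zeta_1$,
\begin{equation}\label{near}
\begin{aligned}
\big|\partial_h^\kappa\nabla_z^i\big(V_e(h,h+z)-V_e^0(z)\big)\big|&\leq Cr\,\zeta^{-i},\\
\big|\partial_h^\kappa\nabla_z^i\big(R_\omega(h,h+z)-R_\omega^0(z)\big)\big|&\leq Cr^3\zeta^{-i}.
\end{aligned}
\end{equation}
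Moreover, as $r\to0$, $V_e\to0$ and $r^{-3}R_\omega\to\Gamma_\omega$ with all derivatives in $(h,x)$. The convergence is uniform for $|h-h_*|\leq\zeta_1$ and $x\in\overline\Omega$ with $|x-h|$ bounded below.
\end{lem}

\begin{proof}
We use the method of reflections. Let $\mc H$ be the space of fields on the unit sphere that have zero flux and belong to $H^k$, where $k$ is large compared with $i$. For $\phi\in\mc H$, let $\mc E\phi$ be the Stokes flow in $\{|y|>1\}$ that has trace $\phi$ and vanishes at infinity. It satisfies
\begin{equation}\label{ext}
|\nabla^i\mc E\phi(y)|\leq C\|\phi\|_{\mc H}\,|y|^{-1-i}.
\end{equation}
Put $\mc E_h\phi(x)=\mc E\phi((x-h)/r)$. At a fixed positive distance from $h$, all derivatives of $\mc E_h\phi$ in $(h,x)$ are $O(r\|\phi\|_{\mc H})$. So the same is true of $\mc I\mc E_h\phi$ in all of $\overline\Omega$. Consequently the operator
\[
\mc K_h\phi(y)=(\mc I\mc E_h\phi)(h+ry)
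\]
and its derivatives in $h$ have norm $O(r)$ on $\mc H$.

The Stokes flow $(\mathrm{Id}-\mc I)\mc E_h\phi$ vanishes on $\partial\Omega$, and its rescaled trace on the ball is $\phi-\mc K_h\phi$. The flow with rescaled trace $\phi_0$ is therefore
\begin{equation}\label{refl}
\mc E_h\phi_0-\mc I\mc E_h\phi_0+\mc E_h\phi_1-\mc I\mc E_h\phi_1,\qquad\phi_1=(\mathrm{Id}-\mc K_h)^{-1}\mc K_h\phi_0 .
\end{equation}
For $\phi_0=e$, we have $\mc E_h\phi_0=V^0_e$, and $\mc I\mc E_h\phi_0$ and $\phi_1$ are $O(r)$ together with their derivatives in $h$. For $\phi_0(y)=r\omega\times y$, we have $\mc E_h\phi_0=R^0_\omega$, and these quantities are $O(r^3)$. In this case the first two terms of \eqref{refl} add up to $r^3\Gamma_\omega$. All the assertions now follow from \eqref{ext} and \eqref{refl}.
\end{proof}

Let $\mc Y$ be the linear span of the fields $\partial_h^\kappa\Gamma_\omega(h_*,\cdot)$, for all $\kappa$ and $\omega$. By Lemmas \ref{hol} and \ref{expansion}, the field $r^{-3}\mc D_{e_1}^{\kappa_1}\mc D_{e_2}^{\kappa_2}\mc D_{e_3}^{\kappa_3}R_\omega$ at $h=h_*$ belongs to $\g(h_*)$ and tends to $\partial_h^\kappa\Gamma_\omega(h_*,\cdot)$. It vanishes on $\partial\Omega$, because $V_e$ and $R_\omega$ do. Hence:
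\begin{equation}\label{approx}
\parbox{0.86\textwidth}{every $\Gamma\in\mc Y$ is the limit as $r\to0$, in $C^\infty_{\rm loc}(\overline\Omega\setminus\{h_*\})$, of fields $\Gamma_r\in\g(h_*)$ that vanish on $\partial\Omega$.}
\end{equation}

\subsection{A Runge property}

Near $\partial\Omega$ we write $d=\dist(\cdot,\partial\Omega)$ and $n=\nabla d$.

\begin{lem}\label{runge}
\textup{(a)} If $x_1,x_2\in\Omega\setminus\{h_*\}$ are distinct, the map $\Gamma\mapsto(j_{x_1}\Gamma,j_{x_2}\Gamma)$ sends $\mc Y$ onto $\mc P\times\mc P$.

\textup{(b)} For every $y\in\partial\Omega$, there is $\Gamma\in\mc Y$ with $\partial_n^2(\Gamma\cdot n)(y)\neq0$.
\end{lem}

\begin{proof}
In case (a), let $S=\{x_1,x_2\}$ and let $\mc L$ be a linear form in $(j_{x_1}Y,j_{x_2}Y)$. In case (b), let $S=\{y\}$ and $\mc LY=\partial_n^2(Y\cdot n)(y)$. We assume that $\mc L$ vanishes on $\mc Y$. Denote by $\mc SF$ the solution of
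\[
-\Delta v+\nabla\pi=F,\qquad\div v=0\quad\text{in }\Omega,\qquad v=0\quad\text{on }\partial\Omega,
\]
and define a distribution $U$ on $\Omega\setminus S$ by $\langle U,F\rangle=\mc L\mc SF$.

We first prove that $U=0$. Since $\mc S$ annihilates gradients of test functions, $\div U=0$. For $\psi\in C_c^\infty(\Omega\setminus S)$, we have $\mc L\mc S(-\Delta\curl\psi)=\mc L\curl\psi=0$, so $\curl U$ is harmonic. Let $h$ be near $h_*$, and let $\chi$ be a bump function of integral $1$, radial about $h$ and with small support. By Newton's theorem, $\Gamma_\omega(h,\cdot)=4\pi\,\mc S\curl(\chi\omega)$ outside $\supp\chi$. The mean value property then gives
\[
\mc L\Gamma_\omega(h,\cdot)=4\pi\,\omega\cdot\curl U(h).
\]
Thus all derivatives of $\curl U$ vanish at $h_*$. It follows that $\curl U=0$ on the connected set $\Omega\setminus S$, and that $U$ is harmonic there.

Let now $\chi$ be a cutoff equal to $1$ near a point of $\partial\Omega\setminus S$, with support disjoint from $S$. Local regularity for the Stokes system near $S$ gives
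\[
|\mc L\mc S(\chi F)|\leq C\|\mc S(\chi F)\|_{H^1(\Omega)}\leq C\|F\|_{H^{-1}(\Omega)} .
\]
So $\chi U\in H^1_0(\Omega)$. Near that boundary point, the extension of $U$ by zero is therefore divergence-free and curl-free, hence harmonic. It vanishes on an open set, so $U=0$. We have proved that
\begin{equation}\label{LS}
\mc L\mc SF=0\qquad\text{for all }F\in C_c^\infty(\Omega\setminus S).
\end{equation}

(a) Let $p_1,p_2\in\mc P$. Choose a divergence-free $Y\in C_c^\infty(\Omega)$ that equals $p_i(\cdot-x_i)$ near $x_i$. As $\Delta p_i$ is constant, there is $\pi\in C_c^\infty(\Omega)$ such that $F=-\Delta Y+\nabla\pi$ vanishes near $S$. Then $\mc LY=\mc L\mc SF=0$. So $\mc L=0$ on $\mc P\times\mc P$, which proves (a).

(b) The operator $\mc S$ is continuous from $W^{1,4}(\Omega)$ to $W^{3,4}(\Omega)\subset C^2(\overline\Omega)$. Hence \eqref{LS} extends to all $F\in W_0^{1,4}(\Omega)$. Consider
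\[
Y=\curl(d^2A+d^3A'),\qquad\pi=d\,b,
\]
where $A$, $A'$ and $b$ are smooth and supported near $\partial\Omega$. Then $Y=0$ on $\partial\Omega$ and $\mc LY=2\,n\cdot\curl A(y)$. We choose $A$ so that this number is not zero. On $\partial\Omega$,
\[
F:=-\Delta Y+\nabla\pi=-\Delta\curl(d^2A)-6\,n\times A'+b\,n ,
\]
and we choose $A'$ and $b$ so that this vanishes. Then $F\in W_0^{1,4}(\Omega)$ and $\mc L\mc SF=\mc LY\neq0$. This contradiction proves (b).
\end{proof}

\subsection{Verification of the hypotheses}

\begin{prop}\label{hyp}
There is $r_0>0$, depending only on $\Omega$, such that for $r<r_0$ the space $\g=\g(h_*)$ satisfies \textup{(H1)--(H3)} on $M=\Fh(h_*)$.
\end{prop}

\begin{proof}
We shall use twice the following fact. If a divergence-free field vanishes on a smooth surface, then its normal component vanishes there to second order. In what follows, $\zeta=|x-h_*|$.

\underline{Step 1: near the ball.} We claim that there is $\zeta_0\in(0,\zeta_1)$, independent of small $r$, such that at each point with $r<\zeta\leq\zeta_0$ some $Y\in\g$ satisfies $Y\cdot\nu\neq0$.

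Take unit vectors $e,\omega$ with $e\cdot(\omega\times\nu)=1$ at the given point, and let $Y=\mc D_eR_\omega$. In the variables $(h,z)$,
\[
Y=(e\cdot\nabla_h)R_\omega+[V_e-e,R_\omega].
\]
We compare it with $Y^0=[V_e^0-e,R^0_\omega]$. We have $R_\omega^0\cdot\nu=0$ and
\[
(V_e^0-e)\cdot\nu=-\vartheta(\zeta)\,e\cdot\nu,\qquad\vartheta(\zeta)=1-\frac{3r}{2\zeta}+\frac{r^3}{2\zeta^3}=\Big(1-\frac r\zeta\Big)^2\Big(1+\frac r{2\zeta}\Big).
\]
Applying the derivation $Y^0$ to the function $\zeta$, we obtain at the given point
\[
Y^0\cdot\nu=R^0_\omega\cdot\nabla\big(\vartheta\,e\cdot\nu\big)=\vartheta\,\frac{r^3}{\zeta^3}\,e\cdot(\omega\times\nu)\geq\Big(1-\frac r\zeta\Big)^2\frac{r^3}{\zeta^3}.
\]
By \eqref{near} and $r\leq\zeta$, we have $|\nabla^i(Y-Y^0)|\leq Cr^3\zeta^{-2-i}$ for $i\leq2$. On the sphere $\zeta=r$, the field $V_e-e$ vanishes, while $R_\omega=\omega\times z$ is tangent and independent of $h$. So $Y$ vanishes on this sphere, and so does $Y^0$. Both fields are divergence-free. Using Taylor's formula along rays for $\zeta\leq2r$, and the bound with $i=0$ for $\zeta\geq2r$, we get
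\[
|(Y-Y^0)\cdot\nu|\leq C\Big(1-\frac r\zeta\Big)^2\frac{r^3}{\zeta^2}.
\]
The claim follows with $\zeta_0<1/C$.

\underline{Step 2: near the wall.} By Lemma \ref{runge}(b) and the compactness of $\partial\Omega$, there are finitely many $\Gamma\in\mc Y$ and constants $c,d_0>0$ with the following property. On each inward normal segment of length $d_0$, one of these fields satisfies $|\partial_n^2(\Gamma\cdot n)|\geq c$. For small $r$, the same holds with $c/2$ for the fields $\Gamma_r$ of \eqref{approx}. Since $\Gamma_r\cdot n$ vanishes to second order on $\partial\Omega$, at each point with $0<d\leq d_0$ some $Y\in\g$ satisfies $Y\cdot n\neq0$. We take $d_0$ so small that the collar $\{d\leq d_0\}$ does not meet $\{\zeta\leq\zeta_0\}$ and that
\[
K_0=\{x\in\Omega:\ d\geq d_0,\ \zeta\geq\zeta_0\}
\]
is connected.

\underline{Step 3: (H1) and (H2).} By Lemma \ref{runge}(a) and compactness, there is a finite family in $\mc Y$ whose Taylor polynomials span $\mc P$ at every point of $K_0$. By \eqref{approx}, $j_x\g=\mc P$ for all $x\in K_0$ when $r$ is small. This gives (H2). It also shows that $K_0$ lies in a single orbit $O$ of the group $G$ generated by the flows of $\g$, and that $O$ is open.

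The set $M\setminus O$ is closed in $M$ and invariant under these flows. Suppose that it meets $\{\zeta\leq\zeta_0\}$. Then $\zeta$ attains a maximum on the intersection, at a point where $r<\zeta<\zeta_0$. At this point $Y\cdot\nu=0$ for all $Y\in\g$, contrary to Step 1. In the same way, maximizing $d$ and using Step 2, we see that $M\setminus O$ does not meet $\{d\leq d_0\}$. Hence $O=M$. Since $\g$ is $G$-invariant and spans $\R^3$ on $K_0$, (H1) follows.

\underline{Step 4: (H3).} Choose an open ball $D$ and a compact set $K$, independent of $r$, such that $D\subset K\subset\Omega\setminus\{h_*\}$ and $|\Omega\setminus K|<|D|$. For small $r$, $K\subset M$. Suppose that, for a sequence $r_k\to0$, there are distinct points $x_k\in D$ and $x_k'\in K$ with $\g_{x_k}=\g_{x_k'}$. Passing to a subsequence, we may assume that $x_k\to x$, $x'_k\to x'$ and $(x'_k-x_k)/|x'_k-x_k|\to e$.

By Lemma \ref{runge}(a), there are six fields $\Gamma\in\mc Y$ for which the following vectors form a basis of $\R^6$: the vectors $(\Gamma(x),\Gamma(x'))$ if $x\neq x'$, and the vectors $(\Gamma(x),(e\cdot\nabla)\Gamma(x))$ if $x=x'$. We apply \eqref{approx}, with a difference quotient in the second case. For large $k$, the vectors $(\Gamma_{r_k}(x_k),\Gamma_{r_k}(x'_k))$ form a basis of $\R^6$. This contradicts $\g_{x_k}=\g_{x'_k}$.
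\end{proof}

\subsection{Proof of Theorem \ref{quasi}}

\begin{proof}
Let $r<r_0$ and $M=\Fh(h_*)$, and let $\mc G$ be the closure of $G(h_*)$ in $L^2(M)$. Its elements preserve the measure. Composition is continuous on measure-preserving maps, so $\mc G$ is closed under composition.

Let $\psi\in C_c^\infty(M;\R^3)$. By Proposition \ref{hyp} and Theorem \ref{density}, there are $Y_k\in\g(h_*)$ that converge locally uniformly to $\curl\psi$. The field $\curl\psi$ is Lipschitz, and each of its trajectories stays in a compact subset of $M$. By Gronwall's lemma, $e^{Y_k}\to e^{\curl\psi}$ pointwise. Hence $e^{\curl\psi}\in\mc G$.

We deduce that $\mc G$ contains every measure-preserving map $\Psi:M\to M$. The argument is classical, see \cite{BrG}, and we recall it. Consider two closed cubes in $M$ that share a face. After a similarity, their union is $Q=[-1,1]\times[-\frac12,\frac12]^2$. For an even integer $q$, set $P=(x_1^q+(2x_2)^q)^{2/q}$. The planar field $(\partial_2P,-\partial_1P)$ is odd and homogeneous of degree one. So all its nonconstant orbits have the same period, and after half a period $t_q$ its flow is $-\mathrm{Id}$. Take
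\[
\psi=t_q\,b(P)\,\chi(x_3)\,e_3 .
\]
Here $b$ is smooth and constant near $0$, with $b'=1$ on $[\eta,1-2\eta]$ and $b=0$ on $[1-\eta,\infty)$. The function $\chi\in C_c^\infty(-\frac12,\frac12)$ equals $1$ on $[-\frac12+\eta,\frac12-\eta]$. As $q\to\infty$ and $\eta\to0$, the map $e^{\curl\psi}$ converges in $L^2$ to the half-turn about the $x_3$-axis on $Q$ and to the identity elsewhere. So $\mc G$ contains a map that exchanges the two cubes and fixes the rest. It follows that $\mc G$ realizes every permutation of a finite family of cubes of a grid, provided the family lies in $M$ and is connected through faces.

Divide $M$ into finitely many Borel sets $S_i$ of diameter less than $\eta$. For a fine grid, there is such a family that covers $M$ up to an arbitrarily small measure. Since $|\Psi^{-1}(S_i)|=|S_i|$, we can partition it in two ways, into subfamilies $\mc C_i$ and $\mc C_i'$ with $\#\mc C_i=\#\mc C'_i$, whose unions approximate $\Psi^{-1}(S_i)$ and $S_i$ in measure. An element of $\mc G$ that sends each $\mc C_i$ to $\mc C'_i$ is within $\eta$ of $\Psi$ outside a set of small measure. Thus $\Psi\in\mc G$.

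Finally, let $X_0$ and $X_1$ be the end maps of a stroke from $h_0$ to $h_*$ and of a stroke from $h_*$ to $h_1$. Choose $\phi_k\in G(h_*)$ converging in $L^2$ to $X_1^{-1}\circ\Phi\circ X_0^{-1}$. Then the end maps $X_1\circ\phi_k\circ X_0$ converge to $\Phi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:limit}

We now show that a stroke performed slowly enough has almost the same effect on the compressible fluid as on the quasi-static one. From here on, $V[h;\ell,\omega]$ is extended by the rigid velocity in $\Bh(h)$ and by $0$ outside $\Omega$. It is then Lipschitz and divergence-free on $\R^3$. The resistance matrix $\mc R(h)$ is defined by
\[
\mc R(h)(\ell,\omega)\cdot(\tilde\ell,\tilde\omega)=\mu\int_\Omega\nabla V[h;\ell,\omega]:\nabla V[h;\tilde\ell,\tilde\omega]\,dx .
\]
It is positive definite and depends smoothly on $h\in\Omega^r$.

Let $(\widehat h,\widehat\omega)$ be a stroke from $h_0$ to $h_1$ that is at rest near $s=0$ and $s=1$, and let $X$ be its end map. Set $(\widehat w,\widehat\tau)=\mc R(\widehat h)(\widehat h',\widehat\omega)$. Choose a radial $\chi\in C_c^\infty(\{|z|<r/2\})$, nonnegative and of integral $1$. With $c=\frac23\int\chi|z|^2dz$, define
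\[
\widehat f(s,x)=\rho_{\mc B}^{-1}\chi(z)\big(\widehat w(s)+c^{-1}\widehat\tau(s)\times z\big),\qquad z=x-\widehat h(s).
\]
Then $\widehat f\in C_c^\infty((0,1)\times\Omega;\R^3)$ and, for every $h\in\R^3$,
\begin{equation}\label{moments}
\rho_{\mc B}\int\widehat f\,dx=\widehat w,\qquad\rho_{\mc B}\int(x-h)\times\widehat f\,dx=\widehat\tau+(\widehat h-h)\times\widehat w .
\end{equation}

\begin{prop}\label{slow}
Let $T_n\to\infty$. Let $(\rho_n,u_n,h_n,\omega_n)$ be weak solutions satisfying \eqref{data} with $T=T_n$, with energies $E_n$ and Lagrangian measures $\Pi_n$. Then
\[
\|E_n\|_{L^\infty(0,T_n)}\to0,\qquad\sup_{0\leq s\leq1}|h_n(T_ns)-\widehat h(s)|\to0,\qquad\int|\xi(T_n)-X(\xi(0))|^2\,d\Pi_n\to0 .
\]
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. We use the time $s=t/T_n$ and keep the notation $\rho_n$, $h_n$, $E_n$, $\mc B_n$, $\mc F_n$. We set $v_n=T_nu_n$ and $\varpi_n=T_n\omega_n$. The continuity equation then holds for $(\rho_n,v_n)$.

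\underline{Step 1: a priori estimates.} By \eqref{energy},
\[
E_n(s)+\frac\mu{T_n}\int_0^s\|\nabla v_n\|_{L^2}^2\leq\frac1{T_n}+\frac C{T_n}\int_0^s\|\rho_n\|_{L^{6/5}}\|\nabla v_n\|_{L^2}.
\]
The total mass is conserved and bounded, so $\|\rho_n\|_{L^{6/5}}^2\leq\|\rho_n\|_{L^1}\|\rho_n\|_{L^{3/2}}\leq C(1+E_n)$. Young's inequality and Gronwall's lemma give
\[
\|E_n\|_{L^\infty(0,1)}\leq C/T_n,\qquad\|v_n\|_{L^2(0,1;H^1_0(\Omega))}\leq C .
\]
Therefore $\|\rho_n(s)-\overline\rho\|_{L^\gamma(\mc F_n(s))}\to0$ uniformly in $s\in[0,1]$. Here we use the continuity of $\rho_n$ in $L^1$ to pass from almost every $s$ to every $s$.

Since $|h_n'|+|\varpi_n|\leq C\|v_n\|_{L^2}$, we may assume that $v_n\rightharpoonup v$ in $L^2(0,1;H^1_0(\Omega))$, that $h_n\to h$ uniformly and weakly in $H^1(0,1)$, and that $\varpi_n\rightharpoonup\omega$ in $L^2(0,1)$. In $\Bh(h(s))$ we have $v=h'+\omega\times(x-h)$. The function $\rho_n+(\overline\rho-\rho_{\mc B})\mathbf 1_{\mc B_n}$ solves the continuity equation with velocity $v_n$, and it tends to $\overline\rho$ in $L^\infty(0,1;L^\gamma(\Omega))$. Hence $\div v=0$.

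\underline{Step 2: identification of the limit.} Fix $\delta\in(0,r/2)$ such that $\dist(\widehat h(s),\partial\Omega)>r+2\delta$ for all $s$. Let $[0,s_1)$ be the largest subinterval of $[0,1)$, starting at $0$, on which $|h-\widehat h|<\delta$. On this interval, $\supp\widehat f(s,\cdot)\subset\Bh(h(s))$.

Let $I\subset(0,s_1)$ be a compact interval and let $b\in C_c^\infty(\mathring I)$. Let $\psi\in C_c^\infty(\Omega;\R^3)$ be divergence-free, and rigid in a ball that contains the closure of $\Bh(h(s))$ for all $s\in I$. For large $n$, the function $b(s)\psi(x)$ is admissible in \eqref{weak}. The pressure drops out, and we get
\[
\int_0^1\!\!\int_\Omega b\,\big(\mu\nabla v_n:\nabla\psi-\rho_n\widehat f\cdot\psi\big)=\frac1{T_n}\int_0^1\!\!\int_\Omega\big(b'\rho_nv_n\cdot\psi+b\,\rho_nv_n\otimes v_n:\nabla\psi\big).
\]
The right-hand side tends to $0$, because $\rho_n$ is bounded in $L^\infty(L^{3/2})$ and $v_n$ in $L^2(L^6)$. Hence
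\begin{equation}\label{limit}
\mu\int_\Omega\nabla v(s):\nabla\psi\,dx=\rho_{\mc B}\int_\Omega\widehat f(s)\cdot\psi\,dx
\end{equation}
for almost every $s\in I$. By using countably many $I$ and $\psi$, we see that for almost every $s\in(0,s_1)$, \eqref{limit} holds for all divergence-free $\psi\in C_c^\infty(\Omega)$ that are rigid near the closure of $\Bh(h(s))$.

Such fields are dense among the divergence-free fields of $H^1_0(\Omega)$ that are rigid in $\Bh(h(s))$. Indeed, after subtracting one of them, we are left with a divergence-free field in $H^1_0(\Fh(h(s)))$, and this is a limit of divergence-free test functions in $\Fh(h(s))$.

Taking $\psi=0$ in the ball, we obtain $v=V[h;h',\omega]$. Taking next $\psi=V[h;\tilde\ell,\tilde\omega]$ and using \eqref{moments}, we find
\[
\mc R(h)(h',\omega)=\big(\widehat w,\ \widehat\tau+(\widehat h-h)\times\widehat w\big),\qquad h(0)=h_0 .
\]
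This is a differential equation for $h$ with smooth coefficients, and $\widehat h$ solves it. So $(h,\omega)=(\widehat h,\widehat\omega)$ on $(0,s_1)$, which forces $s_1=1$. We conclude that $h=\widehat h$ and $v=V[\widehat h;\widehat h',\widehat\omega]$.

\underline{Step 3: the particles.} Let $X_i$ be a component of $X$. Define $\theta_n(s)$ by
\[
\int\varphi\,\theta_n(s)\,dx=\int X_i(\xi(0))\,\varphi(\xi(T_ns))\,d\Pi_n(\xi)\qquad(\varphi\in C_c(\R^3)).
\]
By the definition of a Lagrangian measure,
\[
|\theta_n|\leq C\rho_n,\qquad\partial_s\theta_n+\div(\theta_nv_n)=0,\qquad\theta_n(0)=X_i\,\rho_n(0)\,\mathbf 1_{\Fh(h_0)} .
\]
So $\theta_n$ is bounded in $L^\infty(L^\gamma)$, and $\theta_nv_n$ is bounded in $L^2(L^1)$. Since $\gamma>6/5$, the embedding $L^\gamma(\Omega)\subset H^{-1}(\Omega)$ is compact. By the Arzel\`a--Ascoli theorem, a subsequence of $\theta_n$ converges to some $\theta$ in $C([0,1];H^{-1}(\Omega))$, and weakly in $L^\gamma$ for each $s$. Therefore $\theta_nv_n\to\theta v$ in the sense of distributions.

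Thus $\theta$ solves the continuity equation with the Lipschitz divergence-free velocity $v$, with initial value $\overline\rho X_i\mathbf 1_{\Fh(h_0)}$. By uniqueness, $\theta(1,x)=\overline\rho\,x_i\mathbf 1_{\Fh(h_1)}(x)$. Summing over $i$, we obtain
\[
\int X(\xi(0))\cdot\xi(T_n)\,d\Pi_n\to\overline\rho\int_{\Fh(h_1)}|x|^2dx .
\]
By Step 1, and because $X$ preserves the volume, $\int|\xi(T_n)|^2d\Pi_n$ and $\int|X(\xi(0))|^2d\Pi_n$ have the same limit. Expanding the square proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r_0$ be given by Theorem \ref{quasi}. Choose a stroke from $h_0$ to $h_1$, at rest near its ends, whose end map satisfies
\[
\overline\rho\int_{\Fh(h_0)}|X-\Phi|^2dx\leq\frac\eps4 .
\]
Define $\widehat f$ as above, and $\delta$ as in Step 2. If no $T_0$ had the required property, there would be $T_n\to\infty$ and weak solutions satisfying \eqref{data} for which one of (i)--(iii) fails.

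By Proposition \ref{slow}, (ii) holds for large $n$. We also have $|h_n(t)-\widehat h(t/T_n)|<\delta<r/2$ for all $t$, which gives (i). Finally,
\[
\int|\xi(T_n)-\Phi(\xi(0))|^2d\Pi_n\leq2\int|\xi(T_n)-X(\xi(0))|^2d\Pi_n+2\int_{\Fh(h_0)}|X-\Phi|^2\rho_n(0)\,dx .
\]
The first term tends to $0$. Since $\rho_n(0)\to\overline\rho$ in $L^1(\Fh(h_0))$, the limit of the second is at most $\eps/2$. So (iii) also holds for large $n$, and this contradiction ends the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} A. Agrachev and M. Caponigro, Controllability on the group of diffeomorphisms, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{AK} A. Agrachev and B. Kazandjian, Approximate controllability on the group of volume-preserving diffeomorphisms, arXiv:2601.16939.

\bibitem{AS1} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).

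\bibitem{AS2} A. Agrachev and A. Sarychev, Control on the manifolds of mappings with a view to the deep learning, \emph{J. Dyn. Control Syst.} 28 (2022).

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Ar} H. Aref, Stirring by chaotic advection, \emph{J. Fluid Mech.} 143 (1984).

\bibitem{BG} M. Boulakia and S. Guerrero, A regularity result for a solid-fluid system associated to the compressible Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{BrG} Y. Brenier and W. Gangbo, $L^p$ approximation of maps by diffeomorphisms, \emph{Calc. Var. Partial Differential Equations} 16 (2003).

\bibitem{DE} B. Desjardins and M. J. Esteban, On weak solutions for fluid-rigid structure interaction: compressible and incompressible models, \emph{Comm. Partial Differential Equations} 25 (2000).

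\bibitem{Fe} E. Feireisl, On the motion of rigid bodies in a viscous compressible fluid, \emph{Arch. Ration. Mech. Anal.} 167 (2003).

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GH1} O. Glass and T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches, \emph{J. Math. Pures Appl.} 93 (2010).

\bibitem{GH2} O. Glass and T. Horsin, Prescribing the motion of a set of particles in a three-dimensional perfect fluid, \emph{SIAM J. Control Optim.} 50 (2012).

\bibitem{GH3} O. Glass and T. Horsin, Lagrangian controllability at low Reynolds number, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016).

\bibitem{HLS} M. Higaki, J. Liao and F. Sueur, Lagrangian controllability in perforated domains, arXiv:2509.14913.

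\bibitem{JNOR} B. J. Jin, \v S. Ne\v casov\'a, F. Oschmann and A. Roy, Collision/no-collision results of a solid body with its container in a 3D compressible viscous fluid, arXiv:2210.04698.

\bibitem{KNP} O. Kreml, \v S. Ne\v casov\'a and T. Piasecki, Weak-strong uniqueness for the compressible fluid-rigid body interaction, \emph{J. Differential Equations} 268 (2020).

\bibitem{LY} A. Lasota and J. A. Yorke, On the existence of invariant measures for piecewise monotonic transformations, \emph{Trans. Amer. Math. Soc.} 186 (1973).

\bibitem{LSZ} J. Liao, F. Sueur and P. Zhang, Smooth controllability of the Navier--Stokes equation with Navier conditions: application to Lagrangian controllability, \emph{Arch. Ration. Mech. Anal.} 243 (2022).

\bibitem{Ne} V. Nersesyan, Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force, \emph{Nonlinearity} 28 (2015).

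\bibitem{RT} A. Roy and T. Takahashi, Stabilization of a rigid body moving in a compressible viscous fluid, \emph{J. Evol. Equ.} 21 (2021).

\bibitem{SW} A. Shapere and F. Wilczek, Geometry of self-propulsion at low Reynolds number, \emph{J. Fluid Mech.} 198 (1989).

\bibitem{SZAM} H. Shum, M. Zoppello, M. Astwood and M. Morandotti, Control of microparticles through hydrodynamic interactions, arXiv:2406.05235.

\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem{Su} H. J. Sussmann, Orbits of families of vector fields and integrability of distributions, \emph{Trans. Amer. Math. Soc.} 180 (1973).

\bibitem{TTW} T. Takahashi, M. Tucsnak and G. Weiss, Stabilization of a fluid--rigid body system, \emph{J. Differential Equations} 259 (2015).

\bibitem{WIGM} B. J. Walker, K. Ishimoto, E. A. Gaffney and C. Moreau, The control of particles in the Stokes limit, \emph{J. Fluid Mech.} 942 (2022).

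\bibitem{ZSM} M. Zoppello, H. Shum and M. Morandotti, Controllability and kinetic limit of spherical particles immersed in a viscous fluid, arXiv:2410.16793.

\end{thebibliography}

\end{document}
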